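# On Suprema of Gaussian Chaoses of Arbitrary Order and Majorizing Measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the expected supremum of a Gaussian chaos process of order $d$ over $\mathbb R^n$ by a deterministic functional of majorizing measure type. The two quantities agree up to universal constants for $d\le 3$, and up to a factor $C(d)\log^{d-3}n$ for every larger $d$. The dual statement extends Talagrand's subgaussian comparison theorem to multilinear forms in dependent vectors. The main tool is a dimension-free local-to-global inequality for polynomial approximation in Gauss space. We also show that, at order three, any bound using only the moments of scalar chaoses can be off by a power of $n$.

## 1. Introduction and Main Results

Fix $d\ge1$ and $n\ge3$, and let $G=(G^1,\dots,G^d)$ consist of independent standard Gaussian vectors in $\mathbb R^n$. A real array $A=(a_{i_1\dots i_d})$ defines the form
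$$S_A(x)=\sum_{i_1,\dots,i_d=1}^n a_{i_1\dots i_d}\,x^1_{i_1}\cdots x^d_{i_d},\qquad x\in(\mathbb R^n)^d,$$
and $S_A(G)$ is a decoupled Gaussian chaos of order $d$. For a bounded nonempty family $\mathcal A$ of arrays, put
$$Z_{\mathcal A}(x)=\sup_{A\in\mathcal A}|S_A(x)|,\qquad W(\mathcal A)=\mathsf E Z_{\mathcal A}(G).$$
The problem studied here is to describe $W(\mathcal A)$ in deterministic terms for an arbitrary family $\mathcal A$.

We first recall what is known and state the two main theorems. We then explain why the usual form of chaining cannot solve the problem.

### 1.1. Suprema of Chaos Processes

For $d=1$, the answer is Talagrand's majorizing measure theorem [19]:
$$W(\mathcal A)\asymp\gamma_2(\mathcal A\cup\{0\},\|\cdot\|_2).$$
It implies that $\mathsf EZ_{\mathcal A}(X)\lesssim W(\mathcal A)$ for every $1$-subgaussian vector $X$. Liu [15] gave a rate-distortion version, and van Handel [20] strengthened the comparison to convex order.

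For $d=2$, chaining with the Hanson–Wright inequality gives, when $0\in\mathcal A$,
$$W(\mathcal A)\lesssim\gamma_2(\mathcal A,\|\cdot\|_F)+\gamma_1(\mathcal A,\|\cdot\|_{l_2\to l_2}).$$
This cannot be reversed; the search for a two-sided description is discussed in [19, Chapter 15]. Krahmer, Mendelson and Rauhut [13] found a different upper bound for families of Gram matrices. Dai, Su, Ulyanov and Wang [7], who set out to find optimal bounds for such suprema, extended it to $\alpha$-subexponential entries. Minorations are due to Talagrand [17] and to Bednorz, Martynek and Meller [4].

For general $d$, the moments of a single real chaos were determined by Latała [14], and by Meller [16] for log-concave tails. The Banach space moment formula conjectured in [1] was proved in [3] for $d=2$ and by Zhao [22] for all $d$. It expresses the moments of $Z_{\mathcal A}(G)$ through expected suprema, including $W(\mathcal A)$ itself, which it leaves undetermined. Chaining upper bounds of arbitrary order can be found in [11]. For $d\ge3$, which is our main concern, we know of no two-sided description of $W(\mathcal A)$, even up to powers of $\log n$.

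Let $\mathcal P_r$ be the finite-dimensional space of maps $(\mathbb R^n)^r\to\mathbb R^n$ that are affine in each argument, with $\mathcal P_0=\mathbb R^n$. For $1\le k\le d$ and $f\in\mathcal P_{k-1}$, set
$$L_f(x)=\exp\Big(\langle f(x^1,\dots,x^{k-1}),x^k\rangle-\tfrac12|f(x^1,\dots,x^{k-1})|^2\Big).$$
Integration in $x^k$ shows that $\mathsf EL_f(G)=1$. Define
$$\Gamma(\mathcal A)=\inf_\mu\ \sup\Big\{Z_{\mathcal A}(x):\ \int L_f(x)\,\mu(df)\le4\Big\},$$
where $\mu$ runs over finitely supported probability measures on the disjoint union $\mathcal P_0\sqcup\dots\sqcup\mathcal P_{d-1}$.

By Markov's inequality, each $\mu$ singles out a set of Gaussian measure at least $3/4$. Our main result says that this elementary argument accounts for the size of every chaos process.

**Theorem 1.1.** *For every bounded family $\mathcal A$ of arrays of order $d$,*
$$c(d)\,W(\mathcal A)\le\Gamma(\mathcal A)\le C(d)\,(\log n)^{(d-3)_+}\,W(\mathcal A).$$
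*In particular, $W(\mathcal A)\asymp\Gamma(\mathcal A)$ with universal constants when $d\le3$.*

It follows by duality from a comparison theorem.

**Theorem 1.2.** *Let $X=(X^1,\dots,X^d)$ be a random element of $(\mathbb R^n)^d$ such that*
$$\mathsf EL_f(X)\le8\qquad\text{for all }1\le k\le d,\ f\in\mathcal P_{k-1}.\tag{1.1}$$
*Then*
$$\mathsf EZ_{\mathcal A}(X)\le C(d)\,(\log n)^{(d-3)_+}\,W(\mathcal A).$$
*If $(X^1,\dots,X^{d-1})$ is standard Gaussian, the logarithmic factor can be omitted for every $d$.*

**Discussions for our results:**

(i) Condition (1.1) is the usual hypothesis in the theory of self-normalized processes [9], imposed only for multi-affine $f$. No independence or martingale structure is assumed. For $d=1$, Theorem 1.2 is the subgaussian comparison theorem.

(ii) For symmetric arrays, Gaussian decoupling [2] transfers Theorem 1.1 to the corresponding Hermite chaoses. At order two these are the processes $g^\top Ag-\mathsf Eg^\top Ag$ considered in [7].

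(iii) Suppose the Gaussian entries are replaced by independent symmetric log-concave-tailed variables of variance one. By the contraction principle, the expected supremum changes by at most a factor $C(d)\log^dn$. Hence $\Gamma$ also determines these suprema up to powers of $\log n$.

(iv) We have not removed the logarithmic factor for $d\ge4$, and we do not know whether it is necessary. See Section 4.

### 1.2. Scalar Moments Do Not Suffice

In $L_f$, a chaos is compared with its own conditional variance. This random normalization cannot be replaced by moments.

**Proposition 1.1.** *For $d=3$, there are a random $X$ and a finite family $\mathcal A$ such that*
$$\|q(X)\|_{p}\le C\|q(G)\|_{p}$$
*for all real multi-affine polynomials $q$ and all $p\ge2$, whereas*
$$\mathsf EZ_{\mathcal A}(X)\ge c\,n^{1/6}(\log n)^{-1/2}\,W(\mathcal A)>0.$$

A chaining or convex hull bound that uses only upper estimates for $\|q(G)\|_p$ applies to this $X$ as well. It therefore overestimates $W(\mathcal A)$ by a power of $n$.

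### 1.3. Organization of the paper

Section 2 collects the information-theoretic tools. Section 3.1 proves the local-to-global inequality. Sections 3.2 and 3.3 use it to replace the components of $X$ by Gaussian vectors one at a time. The theorems are proved in Sections 3.4 and 3.5. Section 4 discusses what remains open, and the Appendix proves Proposition 1.1.

## 2. Preliminaries

### 2.1. Notations

We write $|\cdot|$ for the Euclidean norm and $\|v\|_p=(\mathsf E|v|^p)^{1/p}$. From now on, implicit constants depend only on $d$, and
$$\delta=n^{-d}.$$
The Gaussian law with mean $a$ and covariance $\tau\,\mathrm{Id}$ is $\mathcal N(a,\tau)$, and $\mathcal N=\mathcal N(0,1)$.

Mutual information is denoted by $I$ and relative entropy by $D$. The expression $D(u\mid\zeta\,\|\,P)$ is the expected relative entropy of the conditional law of $u$ given $\zeta$ with respect to $P$, where $P$ may depend on $\zeta$. We use the chain rules, data processing, and the Gibbs principle
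$$\log\int e^\phi\,dP=\sup_\nu\Big\{\int\phi\,d\nu-D(\nu\|P)\Big\}.\tag{2.1}$$

All random elements take values in standard Borel spaces, and the probability space is extended when needed. An auxiliary element specified by its joint law with some variables is always realized *conditionally independently of everything else*, given those variables. If $f_1,f_2$ are conditionally independent given $\omega$, and $\zeta$ is a function of $\omega$, then
$$I(f_1,f_2;\omega\mid\zeta)\le I(f_1;\omega\mid\zeta)+I(f_2;\omega\mid\zeta).\tag{2.2}$$

For an $n\times n$ matrix $M$, put $Q=(\mathrm{Id}+MM^\top)^{-1}$ and $\Pi=\mathrm{Id}-Q$. Completing the square gives
$$\begin{aligned}\Lambda_M(b,y)&:=\log\int e^{\langle b+Mu,y\rangle-|b+Mu|^2/2}\,\mathcal N(du)\\&=\tfrac12\log\det Q+\tfrac12\langle y,\Pi y\rangle+\langle Qb,y\rangle-\tfrac12\langle b,Qb\rangle.\end{aligned}\tag{2.3}$$

### 2.2. Polynomial Rate-Distortion Functions

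For random $x\in(\mathbb R^n)^r$, $v\in\mathbb R^n$ and $\zeta$, define
$$\mathcal R_x(v\mid\zeta)=\inf_f\big\{I(f;x,v\mid\zeta)+\mathsf E|v-f(x)|^2\big\},$$
where $f$ is a random element of $\mathcal P_r$. This is the cost of describing $v$ as a polynomial in $x$ when $\zeta$ is known. When $r=0$ we write $\mathcal R(v\mid\zeta)$. A constant $\zeta$ is omitted.

**Lemma 2.1.**

(i) *The quantity $\mathcal R_x(sv\mid\zeta)$ is a nondecreasing function of $|s|$. Moreover, $\mathcal R_x(v\mid\zeta)\le\mathsf E|v|^2$ and*
$$\mathcal R_x(v+v'\mid\zeta)\le2\mathcal R_x(v\mid\zeta)+2\mathcal R_x(v'\mid\zeta).$$

(ii) $\mathcal R_x(v\mid\zeta,\eta)\le\mathcal R_x(v\mid\zeta)\le\mathcal R_x(v\mid\zeta,\eta)+I(\eta;x,v\mid\zeta)$.

(iii) $\mathcal R(v\mid\zeta)\lesssim\mathcal R(v\mid\zeta,\eta_1)+\mathcal R(v\mid\zeta,\eta_2)+I(\eta_1;\eta_2\mid\zeta)$.

*Proof.* For (i), scale the approximants, take $f=0$, or add two approximants and use (2.2). Part (ii) is the chain rule.

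For (iii), let $U_i$ be nearly optimal for $\mathcal R(v\mid\zeta,\eta_i)$. Then
$$\begin{aligned}I(U_1;U_2\mid\zeta)&\le I(\eta_1;\eta_2\mid\zeta)+I(\eta_1;U_2\mid\zeta,\eta_2)+I(U_1;U_2,\eta_2\mid\zeta,\eta_1)\\&\le I(\eta_1;\eta_2\mid\zeta)+I(U_2;v\mid\zeta,\eta_2)+I(U_1;v\mid\zeta,\eta_1).\end{aligned}$$
Use $U_2$ as an approximant of $U_1$, and apply (i) to $v=U_1+(v-U_1)$. ∎

By (i), if $v_m\to v$ in $L_2$, then
$$\mathcal R_x(v\mid\zeta)\le2\liminf_m\mathcal R_x(v_m\mid\zeta).\tag{2.4}$$

### 2.3. Gaussian Couplings

The next lemma is an entropic form of Borell's reverse hypercontractivity [5]. Let $\mathcal N_\kappa$ be the Gaussian law of two standard vectors with cross-covariance $\kappa\,\mathrm{Id}$.

**Lemma 2.2.** *If $|\kappa|<1$ and $D(\nu\|\mathcal N)<\infty$, there is a coupling $\pi$ of $\nu$ with itself such that*
$$D(\pi\|\mathcal N_\kappa)\le\frac2{1-|\kappa|}D(\nu\|\mathcal N).$$

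*Proof.* Let $g\mapsto g+u(g)$ be the optimal quadratic transport from $\mathcal N$ to $\nu$. Talagrand's inequality [18] gives $\mathsf E|u(g)|^2\le2D(\nu\|\mathcal N)$. Take $(g,g')\sim\mathcal N_\kappa$, and let $\pi$ be the law of $(y,y')=(g+u(g),g'+u(g'))$.

The density of $\mathcal N_\kappa$ with respect to $\mathcal N\otimes\mathcal N$ is proportional to $e^{-q}$, where
$$q(y,y')=\frac{\kappa^2(|y|^2+|y'|^2)-2\kappa\langle y,y'\rangle}{2(1-\kappa^2)}.$$
Therefore
$$D(\pi\|\mathcal N_\kappa)=2D(\nu\|\mathcal N)+\big[I(y;y')-I(g;g')\big]+\big[\mathsf Eq(y,y')-\mathsf Eq(g,g')\big].$$
The first bracket is nonpositive. In the second, the terms linear in $u$ vanish because $\mathsf E[g'\mid g]=\kappa g$. What remains is
$$\mathsf Eq(u(g),u(g'))\le\frac{|\kappa|}{1-|\kappa|}\,\mathsf E|u(g)|^2.\qquad∎$$

The following maximum entropy construction is due to Hua, Song and Tudose [12]. We include its short proof.

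**Lemma 2.3.** *Let $g\sim\mathcal N$, let $\iota$ be finite-valued, and put $\pi_i=\mathsf P\{\iota=i\}>0$ and $y_i=\mathsf E[g\mid\iota=i]$. Then $\mathcal N=\sum_i\pi_i\nu_i$ for probability measures satisfying*
$$\int e^{\langle h,u-y_i/2\rangle}\,\nu_i(du)\le e^{|h|^2/2}\qquad\text{for all }h.$$

*Proof.* On the subspace $\sum\pi_ia_i=0$, $\sum\pi_ib_i=0$, consider the strictly convex function
$$\Psi(a,b)=\mathsf E\log\sum_i\pi_ie^{\langle a_i,g\rangle+b_i}-\tfrac12\sum_i\pi_i\langle a_i,y_i\rangle.$$
The function $m(a,b)=\mathsf E\max_i(\langle a_i,g\rangle+b_i)$ is positively homogeneous and positive away from the origin. It dominates $\sum\pi_i\langle a_i,y_i\rangle$. Thus $\Psi\ge m/2+\log\min_i\pi_i$, and $\Psi$ has a unique minimizer.

At the minimizer, set
$$\nu_i(du)=\frac{e^{\langle a_i,u\rangle+b_i}}{\sum_j\pi_je^{\langle a_j,u\rangle+b_j}}\,\mathcal N(du).$$
The first-order conditions, together with $\sum\pi_iy_i=0$, say that $\nu_i$ has mass one and mean $y_i/2$. Its density with respect to $\mathcal N$ is log-concave. By the Brascamp–Lieb variance inequality, all its exponential tilts have covariance at most $\mathrm{Id}$, which proves the claim. ∎

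Both constructions use unique optimizers, which depend measurably on the data. They may therefore be applied conditionally.

### 2.4. The Generic Chaining

For $Y\in L_2$, let $[Y]_{x\mid\zeta}$ be the least $K$ such that
$$\mathsf E\langle f(x),Y\rangle\le K\Big(\delta+I(f;x,Y\mid\zeta)+\tfrac12\mathsf E|f(x)|^2\Big)\tag{2.5}$$
for all random $f\in\mathcal P_r$ with $f(x)\in L_2$. By our convention, $(x,Y)$ may be replaced in the information term by any fixed larger collection of variables. Hence $[\,\cdot\,]_{x\mid\zeta}$ is a seminorm.

For $\zeta$-measurable $F\in\mathcal P_r$, we have
$$[Y]_{x\mid\zeta}\le\frac{\|Y\|_2}{\sqrt{2\delta}},\qquad|\mathsf E\langle F(x),Y\rangle|\le\sqrt{2\delta}\,[Y]_{x\mid\zeta}\|F(x)\|_2.\tag{2.6}$$
The first bound is Cauchy–Schwarz, and the second follows by testing multiples of $F$.

The quantity $[Y]_x$ does not increase if we multiply the components of $x$ by constants, or add to $x$ a vector $H$ independent of $(x,Y)$. Indeed, these operations can be absorbed into $f$, and $I(f,H;x,Y)\le I(f;x,Y,H)$.

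For nonzero $v\in L_2$, define the positively homogeneous functional
$$\gamma_x(v\mid\zeta)=\sqrt\delta\,\|v\|_2+\int_{\sqrt\delta/\|v\|_2}^\infty\mathcal R_x(sv\mid\zeta)\,\frac{ds}{s^2},$$
and put $\gamma_x(0\mid\zeta)=0$.

**Lemma 2.4.** $\mathsf E\langle v,Y\rangle\lesssim[Y]_x\,\gamma_x(v)$.

*Proof.* Assume $0<\gamma_x(v)<\infty$. Put $s_j=2^j\sqrt\delta/\|v\|_2$ and $p_j=\delta+\mathcal R_x(s_jv)$ for $j\ge0$. Monotonicity gives $\sum_jp_j/s_j\lesssim\gamma_x(v)$.

Choose approximants $f_j$ of $s_jv$ with cost at most $p_j$. Then, in $L_2$,
$$v=\frac{f_0(x)}{s_0}+\sum_{j\ge0}\frac{(f_{j+1}-2f_j)(x)}{s_{j+1}}.$$
The bracket in (2.5) is $O(p_0)$ for $f_0$. By (2.2), it is $O(p_j+p_{j+1})$ for $f_{j+1}-2f_j$. Summing proves the lemma. ∎

### 2.5. The Majorizing Measure Theorem

Let $w(v\mid\zeta)$ be the supremum of $\mathsf E\langle v,g\rangle$ over all couplings in which $g\sim\mathcal N$ is independent of $\zeta$. We need the order-one theorem in a rate-distortion form, as in Liu [15]. The proof follows Zadik's argument [21].

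**Lemma 2.5.** *For $v\in L_2$,*
$$\int_0^\infty\mathcal R(sv\mid\zeta)\,\frac{ds}{s^2}\le8\,w(v\mid\zeta).$$

*Proof.* The functional $w$ is continuous in $L_2$. By (2.4) and Fatou's lemma, it suffices to obtain the constant $4$ for finite-valued $v$. We work conditionally on $\zeta$.

Let $g\sim\mathcal N$ be independent of $v$. Kantorovich duality gives a function $\alpha$ on the support of $v$ with
$$w(v)=\mathsf E\alpha(v)+\mathsf E\max_t\big(\langle t,g\rangle-\alpha(t)\big).$$
Set
$$\Phi(s)=\max_t\Big(\langle t,g\rangle-\alpha(t)-\frac s2|t-v|^2\Big).$$
A maximizer $t_s$ is a function of $sv+g$. Moreover, $\Phi'(s)=-|t_s-v|^2/2$ almost everywhere, and $\Phi(s)\ge\langle v,g\rangle-\alpha(v)$. Hence $m(s)=\mathsf E|v-\mathsf E[v\mid sv+g]|^2$ satisfies
$$\int_0^\infty m(s)\,ds\le\int_0^\infty\mathsf E|t_s-v|^2\,ds\le2w(v).$$
By [10], $I(v;sv+g)=\int_0^su\,m(u)\,du$. The approximant $s\,\mathsf E[v\mid sv+g]$ therefore gives
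$$\mathcal R(sv)\le\int_0^su\,m(u)\,du+s^2m(s).$$
Integrate against $s^{-2}ds$. ∎

## 3. Proofs for Our Main Results

In Sections 3.1 and 3.2 we use the following setting. Let $0\le r<d$, and let a random element $z$ determine a standard Gaussian $G\in(\mathbb R^n)^r$. Let $H$ be standard Gaussian and independent of $z$, and put
$$x=\rho G+\sqrt{1-\rho^2}\,H,\qquad\rho^2=3^{-2^r-1}.\tag{3.1}$$

### 3.1. A Local-to-Global Inequality

Suppose that $v$ is nearly determined by $x$, and that for each $z$ it is nearly a polynomial in $x$. The next proposition says that the polynomial can then be chosen almost independently of $z$. The loss is a constant factor, whatever the size of the two costs.

**Proposition 3.1.** *If $\zeta$ is a function of $z$ and is independent of $G$, then*
$$\mathcal R_x(v\mid\zeta)\lesssim\mathcal R(v\mid x,\zeta)+\mathcal R_x(v\mid z).$$

*Proof.* The case $r=0$ is trivial, so let $r\ge1$. Each $B\in\mathcal P_r$ is a sum of parts $B_J$, $J\subset\{1,\dots,r\}$, where $B_J$ is multilinear in the arguments indexed by $J$. We prove the following statement by induction on $|\mathcal J|$.

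**Claim.** Let $\mathcal J$ be a family of subsets of $\{1,\dots,r\}$ that is closed under taking subsets, and let $\tau=3^{-|\mathcal J|-1}$. Suppose that $(\zeta,a,B,x)$ are random, that $B_J=0$ for $J\notin\mathcal J$, and that for some $p>0$
$$D(a\mid\zeta\,\|\,\mathcal N(0,\tau))\le p,\quad D(x\mid\zeta,a,B\,\|\,\mathcal N(a,1-\tau))\le p,\quad\mathcal R(B(x)\mid x,\zeta)\le p.\tag{3.2}$$
Then $\mathcal R_x(B(x)\mid\zeta)\lesssim p$.

To deduce the proposition, let $\mathcal J$ contain all subsets, put $a=\rho G$, and take $B$ nearly optimal for $\mathcal R_x(v\mid z)$. The first quantity in (3.2) is zero, and the second is at most $I(B;x\mid z)$. Lemma 2.1(i) lets us pass between $v$ and $B(x)$.

For empty $\mathcal J$ we have $B=0$, and the claim holds. Otherwise choose a maximal $J\in\mathcal J$ and put $T=B_J$.

*Step 1: a box of evaluation points.* We double the coordinates one at a time, as in the definition of Gowers' box norms. Condition on $(\zeta,a,B)$ and let $\kappa=(5\tau-1)/(1-\tau)$.

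For $k=1,\dots,r$ in turn, apply Lemma 2.2 to $(x^k-a^k)/\sqrt{1-\tau}$, conditionally on all other coordinates present at that stage. This replaces $x^k$ by a pair $(x^k_+,x^k_-)$. Each member of the pair has the same joint law with the other variables as $x^k$ had. By the chain rule, each doubling multiplies the total relative entropy by at most a constant.

Write $x^k_\pm=y^k\pm h^k$. Each corner $y+\sigma h$, $\sigma\in\{\pm1\}^r$, has the same joint law with $(\zeta,a,B)$ as $x$. We identify $x$ with $y+h$. The choice of $\kappa$ gives
$$D\big(y,h\mid\zeta,a,B\,\big\|\,\mathcal N(a,2\tau)\otimes\mathcal N(0,1-3\tau)\big)\lesssim p.\tag{3.3}$$
Since $J$ is maximal,
$$T(h)=2^{-r}\sum_\sigma\Big(\prod_{k\in J}\sigma_k\Big)B(y+\sigma h).$$
Lemma 2.1(i),(ii) and the last bound in (3.2) now yield
$$\mathcal R(T(h)\mid y,h,\zeta)\lesssim p.\tag{3.4}$$

*Step 2: removing the centre of the box.* Conditionally on $(\zeta,a,B,h)$, apply Lemma 2.2 to $(y-a)/\sqrt{2\tau}$ with correlation $-1/2$. This produces two copies $y_1,y_2$ of $y$.

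Under the Gaussian reference law with $a\sim\mathcal N(0,\tau)$, their cross-covariance is $(\tau-\frac12\cdot2\tau)\mathrm{Id}=0$. Thus $y_1,y_2,h$ are independent under that law. By (3.2) and (3.3), their actual law given $\zeta$ has expected relative entropy $O(p)$ from it. Hence
$$I(y_1;y_2\mid h,\zeta)\lesssim p.$$
Bound (3.4) holds for both copies, so Lemma 2.1(iii) gives $\mathcal R(T(h)\mid h,\zeta)\lesssim p$.

*Step 3: resampling the leading part.* Choose $U$ with
$$I(U;T(h)\mid h,\zeta)+\mathsf E|U-T(h)|^2\lesssim p.$$
Let $T'$ be a new sample from the conditional law of $T$ given $(\zeta,h,U)$. Since $(T',h,U)$ and $(T,h,U)$ have the same law,
$$\mathsf E|(T-T')(h)|^2\lesssim p.\tag{3.5}$$
Data processing and (3.3) also give
$$I(T';a,B,y,h\mid\zeta)\le I(T;h,U\mid\zeta)=I(T;h\mid\zeta)+I(T;U\mid h,\zeta)\lesssim p.\tag{3.6}$$

*Step 4: lowering the degree.* Define
$$B'(u)=B(u)-T'(u)-(T-T')(u-y).$$
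Its parts are indexed by $\mathcal J\setminus\{J\}$, and
$$B'(x)=B(x)-T'(x)-(T-T')(h).$$
We check (3.2) for $((\zeta,T'),y,B',x)$, with $3\tau$ in place of $\tau$ and $O(p)$ in place of $p$. The two entropy bounds follow from (3.2) and (3.3), because by (3.6) conditioning on $T'$ costs only $O(p)$. The third bound follows from (3.5), because $T'(x)$ is known given $(x,T')$.

The induction hypothesis gives $\mathcal R_x(B'(x)\mid\zeta,T')\lesssim p$. Adding $T'$ to the approximant and using (3.5), we obtain $\mathcal R_x(B(x)\mid\zeta,T')\lesssim p$. Finally, Lemma 2.1(ii) and (3.6) remove the conditioning on $T'$. ∎

Combining Proposition 3.1 with Lemmas 2.4 and 2.5, we obtain for $z$-measurable $Y\in L_2$
$$\mathsf E\langle v,Y\rangle\lesssim[Y]_G\,\big(w(v\mid x)+\gamma_x(v\mid z)\big).\tag{3.7}$$

### 3.2. Replacing One Vector by a Gaussian Vector

We now dualize (3.7) in the Hilbert space $L_2(\omega)$ of $\mathbb R^n$-valued functions of $\omega=(z,H)$. Put
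$$p(f)=\delta+I(f;\omega\mid z)+\tfrac12\mathsf E|f(x)|^2.$$
Let $\mathcal C$ be the closed convex hull of the vectors $\mathsf E[f(x)\mid\omega]/p(f)$ with $p(f)<\infty$. It is symmetric and lies in the ball of radius $(2\delta)^{-1/2}$. Set
$$\ell_0=\ell_1=1,\qquad\ell_r=\log n\quad(r\ge2).$$

**Lemma 3.1.** *If $v\in\mathcal C$, then $\gamma_x(v\mid z)\lesssim\ell_r$.*

*Proof.* We have $\sqrt\delta\|v\|_2\le1$. For $r=0$, the vector $v$ is $z$-measurable, and there is nothing more to prove. In general, $v$ is a limit of finite sums
$$\sum_j\lambda_j\mathsf E[f_j(x)\mid\omega],\qquad\lambda_j\ge0,\quad\sum_j\lambda_jp(f_j)\le1.\tag{3.8}$$

*The case $r\ge2$.* We use Maurey's sampling argument. For $v$ of the form (3.8), take independent Poisson numbers, with means $s\lambda_j$, of conditionally independent copies of the $f_j$. Let $f$ be their sum. Then
$$\mathsf E|f(x)-sv|^2=s\sum_j\lambda_j\mathsf E|f_j(x)|^2,\qquad I(f;\omega\mid z)\le s\sum_j\lambda_jI(f_j;\omega\mid z).$$
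By (2.4), $\mathcal R_x(sv\mid z)\le4s$ for every $v\in\mathcal C$. The integral defining $\gamma_x$, taken up to $s_1=n^2/(\delta\|v\|_2)$, is therefore $O(\log n)$.

For $s\ge s_1$, use the constant approximant $sv+g$ with an independent $g\sim\mathcal N$. It gives
$$\mathcal R_x(sv\mid z)\le n+\tfrac n2\log(1+s^2\|v\|_2^2)\lesssim n\sqrt{s\|v\|_2}.$$
The rest of the integral is thus $O(\sqrt\delta\|v\|_2)$.

*The case $r=1$.* By (2.4) and Fatou's lemma, it suffices to show that $\int_0^\infty\mathcal R_x(sv\mid z)s^{-2}ds\lesssim1$ for $v$ of the form (3.8). Given $z$, affine maps of $x$ are the same as affine maps of $H$, and we use the latter.

Consider one map $f(u)=Mu+\beta$, with $p=p(f)$ and with $Q,\Pi$ as in (2.3). Applying (2.1) and (2.3) to $-|f(H)|^2/2$ gives
$$\mathsf E\|QM\|_F^2\le\mathsf E\operatorname{tr}\Pi\le-\mathsf E\log\det Q\le2p.$$
Let $H'$ be a new independent standard Gaussian vector, and set
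$$x_\pm=\rho H\pm\sqrt{1-\rho^2}\,H',\qquad\tilde f(u)=Qf(u/\rho)+\Pi f(H).$$
Then $\tilde f(\rho H)=f(H)$ and $\mathsf E|Qf(x_+/\rho)|^2\lesssim p$.

Let $g\sim\mathcal N$ be coupled with $(\omega,H')$ and independent of $(z,x_+)$. By our convention, $I(f;g,x_+\mid z)\le p$. Two applications of (2.1) give
$$\mathsf E\langle Qf(x_+/\rho),g\rangle\le p+\tfrac12\mathsf E|Qf(x_+/\rho)|^2\lesssim p,\qquad\tfrac14\mathsf E|\Pi g|^2\le p+\tfrac12\mathsf E\operatorname{tr}\Pi\lesssim p.$$
Together with Cauchy–Schwarz, these imply $\mathsf E\langle\tilde f(x_+),g\rangle\lesssim p$.

It follows that the $\omega$-measurable affine map $F=\sum_j\lambda_j\mathsf E[\tilde f_j\mid\omega]$ satisfies
$$w(F(x_\pm)\mid x_\pm,z)\lesssim1,\qquad v=\tfrac12\big(F(x_+)+F(x_-)\big).$$
Apply Proposition 3.1 with $(\omega,z,H,\pm H')$ in place of $(z,\zeta,G,H)$. Its last term vanishes, so Lemma 2.5 gives
$$\int_0^\infty\mathcal R_{x_\pm}(sF(x_\pm)\mid z)\,\frac{ds}{s^2}\lesssim1.$$
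Average approximants of $sF(x_+)$ and $sF(x_-)$, absorbing $H'$ into their coefficients. Since $H'$ is independent of $\omega$, this adds no information about $\omega$. Hence $\mathcal R_H(sv\mid z)$ is at most the sum of the two costs, which finishes the proof. ∎

**Proposition 3.2.** *Let $Y\in L_2$ be $z$-measurable, with $[Y]_G\le K$ for some $K>0$. There are a number $\theta\gtrsim1/(K\ell_r)$ and a standard Gaussian vector $G'$ independent of $x$ such that*
$$[G'-\theta Y]_{x\mid z}\le3.$$

*Proof.* Consider the convex subsets of $L_2(\omega)$
$$\mathcal B_1=\{\mathsf E[g\mid\omega]:g\sim\mathcal N\text{ independent of }x\},\qquad\mathcal B_2=\{\Xi:[\Xi]_{x\mid z}\le1\}.$$
The support function of $\mathcal B_1$ is $w(\cdot\mid x)$. The set $\mathcal B_2$ is the polar of $\mathcal C$, so its support function is the gauge of $\mathcal C$.

By (3.7), Lemma 3.1 and separation, $2\theta Y$ lies in the closure of $\mathcal B_1+\mathcal B_2$ for some $\theta\gtrsim1/(K\ell_r)$. Since $\mathcal B_2$ contains a ball about the origin, there is $Y'=\mathsf E[g\mid\omega]\in\mathcal B_1$ with
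$$[Y'-2\theta Y]_{x\mid z}\le2.$$

Choose a finite-valued function $\iota$ of $\omega$ such that $Y''=\mathsf E[g\mid x,\iota]$ satisfies $\|Y''-Y'\|_2\le\sqrt\delta$. By (2.6), $[Y''-Y']_{x\mid z}\le1$.

Apply Lemma 2.3 conditionally on $x$, and sample $G'$ from $\nu_\iota$. Then $G'$ is standard Gaussian and independent of $x$. The vector $\xi=G'-Y''/2$ satisfies $\mathsf E[e^{\langle h,\xi\rangle}\mid\omega]\le e^{|h|^2/2}$. By (2.1),
$$\mathsf E\langle f(x),\xi\rangle-\tfrac12\mathsf E|f(x)|^2\le I(f;\xi\mid\omega)\le I(f;\omega,\xi\mid z),$$
so $[\xi]_{x\mid z}\le1$. The triangle inequality completes the proof. ∎

### 3.3. Stability of the Remaining Vectors

The replacement must preserve the hypotheses on the later components. The next lemma ensures this.

**Lemma 3.2.** *Let $Y,V\in L_2$ and a tuple of vectors $t$ be functions of $z$. Let $x,\Xi$ satisfy $[\Xi]_{x\mid z}\le1/2$, and let $N\sim\mathcal N$ be independent of $\omega=(z,x,\Xi)$. Then*
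$$[V]_{(x,\,Y+\Xi+N,\,t)}\le2[V]_{(x,Y,t)}.$$

*Proof.* We start with a consequence of (2.5). Suppose that $\bar x,\bar Y,\zeta$ are functions of $\omega$ with $[\bar Y]_{\bar x\mid\zeta}\le1$. Let $g_u$ be multi-affine maps depending measurably on $(u,\eta,\zeta)$, where $\eta$ is any random element. Then
$$\mathsf E\log\int e^{\langle g_u(\bar x),\bar Y\rangle-|g_u(\bar x)|^2/2}\,\mathcal N(du)\le\delta+I(\eta;\omega\mid\zeta).\tag{3.9}$$
To see this, sample $u$ from the maximizing measure in (2.1), given $(\eta,\omega)$, and apply (2.5) using
$$I(\eta,u;\omega\mid\zeta)\le I(\eta;\omega\mid\zeta)+D(u\mid\eta,\omega\,\|\,\mathcal N).$$
The exponent is at most $|\bar Y|^2-|g_u(\bar x)|^2/4$. So this relative entropy and $\mathsf E|g_u(\bar x)|^2$ are finite unless the left side of (3.9) is $-\infty$.

By homogeneity, assume $[V]_{(x,Y,t)}\le1/2$. Let $f$ be a random test map, and write
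$$f(x,Y+u,t)=b+Mu,\qquad M=M(x,t).$$
By (2.1),
$$\mathsf E\Big[\langle b+M\Xi+MN,V\rangle-\tfrac12|b+M\Xi+MN|^2\Big]\le\mathsf E\Lambda_M(b+M\Xi,V)+I(f;N\mid\omega).\tag{3.10}$$

Write $|a|_Q^2=\langle a,Qa\rangle$. Formula (2.3) and the identity $M(\mathrm{Id}+M^\top M)^{-1}=QM$ give
$$\begin{aligned}&\tfrac12\Lambda_M(b,2V)+\tfrac12\Lambda_{M^\top}(M^\top V,2\Xi)-\Lambda_M(b+M\Xi,V)\\&\qquad=\tfrac14\langle V,\Pi V\rangle+|M\Xi|_Q^2+\tfrac12|b+M\Xi|_Q^2-\tfrac14|b|_Q^2\ \ge0.\end{aligned}$$

Apply (3.9) to $2V$, with $\eta=f$ and with the maps obtained by shifting the middle argument of $f$ by $u$. This yields
$$\mathsf E\Lambda_M(b,2V)\le\delta+I(f;\omega).$$
Next apply it to $2\Xi$, with $\zeta=z$ and the multi-affine maps $x'\mapsto M(x',t)^\top(V+u)$. This yields
$$\mathsf E\Lambda_{M^\top}(M^\top V,2\Xi)\le\delta+I(f;\omega\mid z)\le\delta+I(f;\omega).$$
Hence (3.10) is at most $\delta+I(f;\omega,N)$, as required. ∎

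### 3.4. The Proof of Theorem 1.2

By monotone convergence we may assume that $\mathcal A$ is finite. Write $W=W(\mathcal A)$ and $X^{<k}=(X^1,\dots,X^{k-1})$. In Steps 1 and 2, $G$ is again a standard Gaussian $d$-tuple.

*Step 1: moments.* For every real multi-affine $q$ and every $m\ge2$,
$$\|q(X)\|_m\le C(m,d)\|q(G)\|_2.\tag{3.11}$$
We prove this by induction on the number of arguments. Write $q=q_0(x^{<k})+\langle f(x^{<k}),x^k\rangle$ with $\|q(G)\|_2\le1$. By orthogonality, the induction hypothesis and Minkowski's inequality, all moments of $q_0(X^{<k})$ and $|f(X^{<k})|$ are bounded. For $U=\langle f(X^{<k}),X^k\rangle$, condition (1.1) applied to $\pm f$ gives
$$\mathsf P\{|U|>u\}\le\mathsf P\{|f(X^{<k})|^2>u\}+16e^{-u/2}.$$
This proves (3.11). In particular, $\|X^k\|_m\le C(m,d)\sqrt n$.

*Step 2: centering the hypothesis.* Multiply the components of $X$ by independent random signs. This preserves (1.1) and $Z_{\mathcal A}(X)$. Fix $f\in\mathcal P_{k-1}$, define $U$ as above, and put $s=\|f(G^{<k})\|_2$. For $0<\lambda\le1/2$,
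$$\cosh(\lambda U)-1\le\lambda^2\min\{\cosh U,\ U^2\cosh(U/2)\}.$$
By symmetry, (1.1), Cauchy–Schwarz and (3.11),
$$\mathsf Ee^{\lambda U-|f(X^{<k})|^2/2}\le1+\lambda^2\min\{8,\sqrt8\,\|U\|_4^2\}\le1+C\lambda^2\min\{1,s^2\}.$$
With $G$ in place of $X$, the same expectation is
$$\mathsf Ee^{-(1-\lambda^2)|f(G^{<k})|^2/2}\le1-c\min\{1,s^2\},$$
by Gaussian hypercontractivity and the Paley–Zygmund inequality.

Replace the law of $X$ by its equal mixture with the law of $G$. The quantity $\mathsf EZ_{\mathcal A}(X)$ drops by at most a factor $2$. The moment bounds are retained, and so is the Gaussian law of $X^{<d}$ when it is assumed. For a small $\lambda=\lambda(d)$, the expectation above is now at most $1$ for every $f$. By (2.1),
$$[X^k]_{X^{<k}}\le1/\lambda,\qquad1\le k\le d.$$

*Step 3: successive replacement.* Choose a random $A\in\pm\mathcal A$ with $S_A(X)=Z_{\mathcal A}(X)$. For $0\le r\le d-1$, we construct tuples
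$$X_{(r)}=(G_{(r)},X^{r+1},\dots,X^d),$$
where $G_{(r)}$ is standard Gaussian in $(\mathbb R^n)^r$. Each remaining $X^k$ will have seminorm $O(1)$ relative to the components preceding it. Put $E_r=\mathsf ES_A(X_{(r)})$, and start with $X_{(0)}=X$.

Given $X_{(r)}$, let $z$ comprise all variables constructed so far. Form $x$ from $G_{(r)}$ as in (3.1), and put $Y=X^{r+1}$. Define the $z$-measurable map $F\in\mathcal P_r$ by
$$\langle F(u),y\rangle=S_A(u,y,X^{r+2},\dots,X^d).$$
On unit vectors, every form in $\mathcal A$ is bounded by $(\pi/2)^{d/2}W$, by Jensen's inequality. Hölder's inequality and Step 1 give the first of the relations
$$\sqrt\delta\,\|F(x)\|_2\lesssim W,\qquad\mathsf E\langle F(x),Y\rangle=\rho^rE_r.\tag{3.12}$$
The second follows by averaging over $H$.

Suppose $r\le d-2$. Take $\theta\gtrsim1/\ell_r$ and $G'$ from Proposition 3.2, and let $N$ be a new independent standard Gaussian vector. Set
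$$\Xi=\frac{G'-\theta Y}6,\qquad y=\frac{G'+6N}{\sqrt{37}}=\frac6{\sqrt{37}}\Big(\frac\theta6Y+\Xi+N\Big).$$
Then $G_{(r+1)}=(x,y)$ is standard Gaussian and $[\Xi]_{x\mid z}\le1/2$. By Lemma 3.2 and the observation following (2.6), the seminorms of the later components at most double. Moreover,
$$\frac{\sqrt{37}}6E_{r+1}=\frac{\theta\rho^r}6E_r+\mathsf E\langle F(x),\Xi\rangle.$$
The last term is $O(W)$ by (2.6) and (3.12). Therefore
$$|E_r|\lesssim\ell_r\big(|E_{r+1}|+W\big).\tag{3.13}$$

*Step 4: the last component.* For $r=d-1$, apply (3.7) directly to $v=\pm F(x)$. Since $F$ is $z$-measurable, $\mathcal R_x(sv\mid z)=0$ for every $s$. Thus $\gamma_x(v\mid z)\lesssim W$ by (3.12).

If $g\sim\mathcal N$ is independent of $x$, then $\mathsf E\langle v,g\rangle\le\mathsf EZ_{\mathcal A}(x,g)=W$. Hence $w(v\mid x)\le W$, and $|E_{d-1}|\lesssim W$. Iterating (3.13) gives
$$\mathsf EZ_{\mathcal A}(X)=E_0\lesssim\Big(\prod_{r=0}^{d-2}\ell_r\Big)W=(\log n)^{(d-3)_+}W.$$
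If $X^{<d}$ is standard Gaussian, we start with $X_{(d-1)}=X$, and no logarithm appears. ∎

### 3.5. The Proof of Theorem 1.1

Let $\mathcal L$ be the convex hull of the functions $L_f$. Each $L\in\mathcal L$ satisfies $\mathsf P\{L(G)\le4\}\ge3/4$. Hence $\Gamma(\mathcal A)$ is at least a median of $Z_{\mathcal A}(G)$. The median and the mean of the norm of a vector-valued Gaussian polynomial of degree $d$ are comparable, with constants depending only on $d$ [6]. This proves the lower bound.

For the upper bound, let $M<\Gamma(\mathcal A)$. Let $L_0\in\mathcal L$ be the average of $L_f$ over the constant maps $f=\pm e_i\in\mathcal P_{k-1}$, for $i\le n$ and $k\le d$. The set
$$\mathcal K=\{x:Z_{\mathcal A}(x)\ge M,\ L_0(x)\le8\}$$
is compact. For any $L\in\mathcal L$, the definition of $\Gamma$, applied to $(L+L_0)/2$, provides $x\in\mathcal K$ with $L(x)\le8$.

By the minimax theorem, there is a probability measure $\nu$ on $\mathcal K$ such that $\int L\,d\nu\le8$ for all $L\in\mathcal L$. A random $X$ with law $\nu$ satisfies (1.1). Theorem 1.2 gives
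$$M\le\mathsf EZ_{\mathcal A}(X)\lesssim(\log n)^{(d-3)_+}W(\mathcal A).\qquad∎$$

## 4. Discussions

(1) The logarithm enters at one place only, the case $r\ge2$ of Lemma 3.1. That lemma concerns the behaviour of polynomial chaining under convex hulls. If it holds with $\ell_r=1$ for all $r\le d-2$, then both theorems hold at order $d$ with no logarithm. All other steps are dimension-free at every order.

(2) Like $\gamma_2$, the functional $\Gamma$ is variational. Any measure $\mu$ gives an upper bound for $W(\mathcal A)$, any law satisfying (1.1) gives a lower bound, and the theorems say that the best such bounds match up to the stated factor. The proof does not provide an efficient way to find $\mu$ for a given family.

## 5. Appendix

*Proof of Proposition 1.1.* Put $m=\lceil n^{2/3}\rceil$. Evaluating a random polynomial of degree less than $2m$ over a binary field gives $2m$-wise independent uniform signs $\sigma\in\{\pm1\}^n$ with at most $(2n)^{2m}$ possible values.

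Let $\varepsilon,\varepsilon'$ be Rademacher vectors, with $\varepsilon,\varepsilon',\sigma$ independent, and set
$$X=\big(\varepsilon,\varepsilon',(\sigma_i\varepsilon_i\varepsilon_i')_{i\le n}\big).$$
Let $\mathcal A$ consist of the diagonal arrays whose diagonals are the possible values of $\sigma$. Then $Z_{\mathcal A}(X)=n$. The Gaussian maximal inequality, applied conditionally on $G^1,G^2$, gives $W(\mathcal A)\lesssim\sqrt{mn\log n}$. This is the required gap.

It remains to compare scalar moments. Split $q$ according to which of the three vectors occur in a monomial. Split the trilinear part further according to which of its three indices coincide. Each piece is a bounded linear combination of averages of $q$ over coordinate sign changes. Its $L_p$ norm at $G$ is therefore $O(\|q(G)\|_p)$, and the pieces can be treated separately.

Given $\sigma$, any two components of $X$ are independent Rademacher vectors. The contraction principle handles the pieces of degree at most two.

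Given $\sigma$, a trilinear piece whose indices are not all equal is a $U$-statistic of order two or three in the independent triples $(X^1_i,X^2_i,X^3_i)$. Its decoupled version uses at most two entries of each triple. That version has the same law as the piece evaluated at three independent Rademacher vectors. Decoupling [8, Theorem 3.1.1] and contraction give the desired bound.

The remaining piece equals $\sum a_i\sigma_i$ at $X$. For $p\le2m$, its $L_p$ norm is $O(\sqrt p\,|a|)$. For $p>2m$, it is at most $n\|a\|_\infty\le p^{3/2}\|a\|_\infty$. On the other hand, Jensen's inequality gives
$$\Big\|\sum_ia_iG^1_iG^2_iG^3_i\Big\|_p\gtrsim\sqrt p\,|a|+p^{3/2}\|a\|_\infty.\qquad∎$$
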